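\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fk}{\mathfrak}
\newcommand{\bd}{\mathbf}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}

\title[Volume growth and recurrence]{Volume growth and recurrence of random walks on a homogeneous space of a Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

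\begin{document}

\begin{abstract}
We show that the quadratic growth conjecture holds for all unimodular homogeneous spaces $Z=G/H$ of a connected Lie group $G$ if and only if the semisimple quotient of $G$ has property (T). For arbitrary connected $G$ we prove the conjecture whenever the component group of $H$ has no non-abelian free subgroup. Transience is obtained without any symmetry, moment or density condition on the random walk.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group and $H$ a closed subgroup such that $Z=G/H$ is \emph{unimodular}, that is, has a non-zero invariant Radon measure. With the base point $z_0=H$ and a compact symmetric neighborhood $B$ of the identity we form the growth function
$$ V_Z(n):=\vol_Z(B^nz_0)\qquad (n\ge 1).$$
The growth is \emph{at most quadratic} if $V_Z(n)=O(n^2)$, and \emph{exponential} if $V_Z(n)\ge ce^{cn}$ for some $c>0$. Neither property depends on $B$.

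A probability measure $\mu$ on $G$ drives a random walk on $Z$, which steps from $z$ to $gz$ with $g$ drawn from $\mu$. The measure is \emph{adapted} if its support generates a dense subgroup. We call $\mu$ \emph{transient on $Z$} if
\begin{equation}\label{trans}
\sum_{k\ge0}\int_C(\mu^{*k}*\delta_z)(C)\,dz<\infty
\end{equation}
for all compact $C\subset Z$, and \emph{recurrent on $Z$} otherwise. The space $Z$ is called \emph{recurrent} if some adapted measure is recurrent on it.

Much of the literature concerns \emph{spread out} measures, those with a non-singular convolution power. They are adapted because $G$ is connected. By the dichotomy of Hennion and Roynette \cite{HR}, a spread out walk either is topologically Harris recurrent or has bounded potential for every compact set. For such walks our notion of recurrence is therefore the usual one.

The \emph{quadratic growth conjecture} asserts:
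\begin{equation}\tag{QG}
Z\text{ is recurrent}\iff Z\text{ has at most quadratic growth.}
\end{equation}
For $Z=G$ it goes back to Guivarc'h and Keane, and for connected groups this case is a theorem of Baldi \cite{Ba}; see \cite{GR} for the history. Homogeneous spaces were studied from about 1980 on by Gallardo and Schott \cite{GS,S}. For spread out walks, (QG) was established by Hebisch and Saloff-Coste \cite[\S10]{HS} when $G$ has polynomial growth, and a $p$-adic analogue is in \cite{RS}. Prohaska \cite{P} states the conjecture for spread out walks and discrete $H$, and proves that quadratic growth is always sufficient. Our concern is with the opposite implication.

The difficulty is that a group of exponential growth can act on a space of slow growth, so that the geometry of $G$ alone decides nothing. In addition, a singular measure gives no direct control over small translations. We deal with the second point in Proposition~\ref{criterion}. It says that all adapted walks are transient as soon as averaging over suitable group elements spreads out the balls of $Z$ fast enough.

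For amenable $G$ we show that $H$ is cocompact in a suitable Zariski closure $J$. Then either the exponential radical of $G$ spreads out the balls of $G/J$ at an exponential rate, or it acts trivially and $V_Z(n)\asymp n^d$ for an integer $d$. The non-compact simple factors of a general $G$ are removed by property (T) or by a density argument.

Factors without property (T) are a true obstruction. For $\SO_0(2,1)$ the mechanism is classical: the hyperbolic surface $\C\setminus\Z$ has exponential growth and recurrent Brownian motion (compare \cite{LM}, and \cite{GR,Be} for random walks). We obtain such examples in all real and complex hyperbolic spaces from theta series. The outcome is:

\begin{theorem}\label{main}
Let $G$ be a connected Lie group.
\begin{enumerate}
\item Statement {\rm (QG)} holds for all unimodular homogeneous spaces of $G$ if and only if the Lie algebra of $G$ has no quotient isomorphic to $\fk{so}(m,1)$ or $\fk{su}(m,1)$ with $m\ge2$.
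\item Statement {\rm (QG)} holds for every unimodular $G/H$ such that the component group of $H$ has no non-abelian free subgroup.
\end{enumerate}
Both assertions remain valid if only spread out measures are admitted.
\end{theorem}

A more precise version is given in Theorem~\ref{final}.

\section{Random walks on unimodular spaces}

We write $\fk g,\fk h,\dots$ for the Lie algebras of $G,H,\dots$, and $H_0$ for the identity component of $H$. Throughout, $G$ is connected and $Z=G/H$ is unimodular. We put $Z_n:=B^nz_0$ and let $\pi$ be the regular representation on the real Hilbert space $L^2(Z)$. The letter $c$ stands for positive constants which may change from line to line.

\subsection{Energy}
For a probability measure $\mu$ on $G$ let $P=\pi(\mu)$ and
$$\En_\mu(f):=\langle(1-P)f,f\rangle=\frac12\int_G\|\pi(g)f-f\|^2\,d\mu(g).$$
The sum in (\ref{trans}) equals $\sum_k\langle P^k1_C,1_C\rangle$. The next lemma is standard; for non-symmetric measures the idea is due to \cite{BLP}.

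\begin{lemma}\label{energy}
Suppose that for every compact $C\subset Z$ there is a constant $c$ with
\begin{equation}\label{hardy}
\langle f,1_C\rangle^2\le c\,\En_\mu(f)\qquad(f\in L^2(Z)).
\end{equation}
Then $\mu$ is transient on $Z$. For symmetric $\mu$ the converse holds.
\end{lemma}

\begin{proof}
Let $0<s<1$ and $f_s=(1-sP)^{-1}1_C$. By (\ref{hardy}),
$$\langle f_s,1_C\rangle=(1-s)\|f_s\|^2+s\En_\mu(f_s)\ge sc^{-1}\langle f_s,1_C\rangle^2 .$$
Thus $\sum_ks^k\langle P^k1_C,1_C\rangle\le c/s$, and we let $s\to1$.

If $\mu$ is symmetric, then $1-sP$ is positive and self-adjoint, so that $\langle f,1_C\rangle^2\le\langle f_s,1_C\rangle\langle(1-sP)f,f\rangle$. Again we let $s\to1$.
\end{proof}

\begin{cor}\label{cutoff}
Let $f_k\in L^2(Z)$ satisfy $0\le f_k\le1$, $f_k\to1$ pointwise, and
$$\sup_k\,\sup_{b\in B}\|\pi(b)f_k-f_k\|<\infty .$$
Then every compactly supported symmetric $\mu$ is recurrent on $Z$. Such functions exist if $Z$ has at most quadratic growth.
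\end{cor}

\begin{proof}
The functions $(g,z)\mapsto f_k(g^{-1}z)-f_k(z)$ are bounded in $L^2(\mu\times\vol_Z)$ and tend to zero pointwise, hence weakly. By Mazur's lemma there are convex combinations $f_k'$ of $f_k,f_{k+1},\dots$ with $\En_\mu(f'_k)\to0$. Since $\langle f_k',1_C\rangle\to\vol_Z(C)$, the inequality (\ref{hardy}) fails.

For the last assertion let $|z|$ be the least $n\ge0$ with $z\in Z_n$, and let $f_k(z)=\max(1-|z|/k,0)$. Then $\|\pi(b)f_k-f_k\|^2\le k^{-2}V_Z(k)$ for $b\in B$.
\end{proof}

The last assertion is the known half of (QG), see \cite[Thm.~1.9]{P}.

\subsection{Change of space and of group}
Let $J\supset H$ be a closed subgroup and $p:Z\to Z'=G/J$ the projection. We say that $p$ has \emph{finite volume} if $p_*\vol_Z$ is finite on some non-empty open set. By invariance it is then a Radon measure, and we take it as $\vol_{Z'}$. In that case the modular functions of $G$, $J$ and $H$ agree on $H$. Hence $\vol_Z$ is obtained by integrating over $Z'$ the translates of an invariant probability measure on $J/H$. If $J/H$ is compact, then $p$ has finite volume.

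\begin{lemma}\label{fibre}
If $p$ has finite volume, then
$$V_Z(n)\le V_{Z'}(n)\le c\,V_Z(n+1),$$
and a measure which is transient on $Z'$ is transient on $Z$.
\end{lemma}

\begin{proof}
The first inequality and the last assertion follow from the inclusion $C\subset p^{-1}(p(C))$. For $g\in B^n$ the set $Z_{n+1}$ contains $g(B\cap J)z_0$. Thus it meets every fiber over $Z'_n$ in a set of measure bounded below, which gives the second inequality.
\end{proof}

Let $G_1\to G$ be a surjective homomorphism of connected Lie groups. Then $Z$ has the same growth for both groups, and adapted measures are mapped to adapted measures. If $G_1$ is the universal covering group, then every adapted $\mu$ arises in this way: lift $\mu$ by a Borel section and convolve with a probability measure of full support on the kernel. In proving transience we may therefore assume that $G$ is simply connected, and we may divide by closed normal subgroups which act trivially.

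\section{A criterion for transience}

\begin{definition}
The space $Z$ is \emph{dispersive} if there exist an integer $k\ge1$ and a number $\theta<(k+2)^{-2}$ with the following property. For each sufficiently large $n$ there is a probability measure $\sigma_n$ on $B^{kn}$ such that
\begin{equation}\label{disp}
\sigma_n\{g\mid g^{-1}z\in Z_n\}\le\theta\qquad(z\in Z).
\end{equation}
\end{definition}

\begin{prop}\label{criterion}
If $Z$ is dispersive, then every adapted measure is transient on $Z$.
\end{prop}

Comparing a function with its averages on growing scales is a familiar device in the analysis on groups, see \cite{VSC}. Here the averages have to be taken over elements which are controlled by $\mu$.

\begin{proof}
Let $\mu$ be adapted, let $\bar\mu$ be its symmetrization, and put $\nu=\sum_{j\ge1}2^{-j}\bar\mu^{*j}$. Then $\nu$ has full support. The triangle inequality gives $\En_{\bar\mu^{*j}}\le j^2\En_\mu$, and hence $\En_\nu\le6\,\En_\mu$.

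Choose an open symmetric neighborhood $O$ of the identity with $O^2\subset B$, and cover $B^2$ by finitely many sets $g_iO$. Now let $f\in L^2(Z)$. As $\nu(g_iO)>0$, we find $s_i\in g_iO$ with
$$\|\pi(s_i)f-f\|\le\delta:=c\,\En_\mu(f)^{1/2}.$$
The finite set $\Sigma=\{s_i\}$ depends on $f$, but $c$ does not. From $g_iO\subset s_iB$ we get $B^2\subset\Sigma B$, and by induction $B^r\subset\Sigma^{r-1}B$. Hence for each $r$ there is a Borel map $y_r:B^r\to\Sigma^{r-1}$ such that
\begin{equation}\label{shadow}
y_r(g)\in gB,\qquad\|\pi(y_r(g))^{-1}f-f\|\le r\delta .
\end{equation}

Let $C\subset Z$ be compact. Choose $n_0$ so large that $C\subset Z_{n_0-1}$ and that $\sigma_n$ exists for $n\ge n_0$. Put $n_j=(k+2)^jn_0$ and define
$$\psi_0=1_C,\qquad\psi_{j+1}=\int\pi(y_{kn_j}(g))\psi_j\,d\sigma_{n_j}(g).$$
These functions are non-negative and have integral $\vol_Z(C)$. We claim that
$$\psi_j\le\theta^j\,1_{Z_{n_j-1}}.$$
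If this holds for $j$, then (\ref{shadow}) gives $\pi(y_{kn_j}(g))\psi_j\le\theta^j1_{gZ_{n_j}}$. Hence $\psi_{j+1}\le\theta^{j+1}$ by (\ref{disp}), and $\psi_{j+1}$ vanishes outside $Z_{(k+1)n_j}\subset Z_{n_{j+1}-1}$. This proves the claim.

In particular $\|\psi_j\|^2\le\theta^j\vol_Z(C)$, so that $\langle f,\psi_j\rangle\to0$. By (\ref{shadow}) we also have $|\langle f,\psi_{j+1}-\psi_j\rangle|\le kn_j\delta\|\psi_j\|$. Summation yields
$$|\langle f,1_C\rangle|\le kn_0\,\delta\,\vol_Z(C)^{1/2}\sum_{j\ge0}\big((k+2)\sqrt\theta\,\big)^j .$$
The series converges, and Lemma~\ref{energy} applies.
\end{proof}

\section{Algebraic hulls}

In this section $G$ is simply connected and amenable. Thus $G=S\ltimes R$, where $R$ is the radical and $S$ is compact semisimple. Let $D$ be the connected normal subgroup with Lie algebra $[\fk g,\fk r]$. It is closed, simply connected and nilpotent, and $G/D\simeq S\times\R^l$. We denote by $\chi:G\to\R^l$ the projection.

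Bold letters denote groups of real points of linear algebraic groups. The following is a variant of Mostow's algebraic hull of a solvable group, see \cite[Ch.~IV]{R}.

\begin{definition}
A \emph{hull} of $G$ is a continuous homomorphism $\iota:G\to\bd G$ with Zariski dense image such that:
\begin{enumerate}
\item $\iota$ maps $D$ isomorphically onto a closed subgroup of the unipotent radical $\bd U$ of $\bd G$;
\item $\chi$ is the composition of $\iota$ with an algebraic homomorphism from $\bd G$ to the vector group $\R^l$.
\end{enumerate}
\end{definition}

Recall that $G$ is of \emph{type} R if all eigenvalues of all $\Ad(g)$ have modulus one. Such groups are amenable and unimodular.

\begin{lemma}\label{hull}
A hull exists. If $G$ is of type {\rm R}, it can be chosen with $\bd G/\bd U$ compact.
\end{lemma}

\begin{proof}
By Ado's theorem $G$ has a finite dimensional representation $\rho$ with injective differential. Let $\iota=(\rho,\chi)$ and let $\bd G$ be the Zariski closure of its image. As $[\fk g,\fk r]$ acts nilpotently in every representation, $\iota(D)$ is a connected unipotent normal subgroup. It is therefore closed, simply connected and contained in $\bd U$. Hence $\iota$ is a hull.

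Let $G$ be of type R, and let $\bd A$ be a maximal split torus of $\bd G$. Since $S$ is compact, $\bd A$ lies in the Zariski closure of $\iota(R)$. This closure acts on $\fk g_\C$ by triangular matrices whose diagonal entries satisfy $\lambda\bar\lambda=1$, because $R$ does. Hence $\bd A$ acts trivially on $\fk g$ and is central in $\bd G$. The algebraic quotient by $\bd A$ is again a hull. It contains no non-trivial split torus, so its reductive quotient is compact.
\end{proof}

\begin{lemma}\label{proper}
Let $\iota$ be a hull, $\bd L\subset\bd G$ a reductive algebraic subgroup and $C\subset\bd G$ compact. Then $\iota^{-1}(C\bd L)$ is relatively compact.
\end{lemma}

\begin{proof}
An algebraic homomorphism from $\bd L$ to $\R^l$ is trivial. Hence $\chi$ is bounded on $\iota^{-1}(C\bd L)$, and this set lies in $C'D$ for some compact $C'\subset G$. If it contains $gx$ with $g\in C'$ and $x\in D$, then $\iota(x)\in\bd U\cap\iota(C')^{-1}C\bd L$. The latter set is compact, since multiplication $\bd U\times\bd L\to\bd G$ is a closed embedding. Thus $x$ stays in a compact set.
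\end{proof}

\begin{prop}\label{cocompact}
Let $\iota$ be a hull and $H\subset G$ any closed subgroup. Let $\bd H$ be the Zariski closure of $\iota(H)$, with unipotent radical $\bd U_H$ and Levi decomposition $\bd H=\bd U_H\bd L$. Then
\begin{equation}\label{synd}
\bd H=\iota(H)\,C\,\bd L
\end{equation}
for a compact set $C$. Moreover, $H$ is cocompact in $J:=\iota^{-1}(\bd H)$.
\end{prop}

\begin{proof}
By (\ref{synd}) we have $J\subset H\iota^{-1}(C\bd L)$, so the last assertion will follow from Lemma~\ref{proper}. For (\ref{synd}) it suffices to show $\bd U_H\subset\iota(H)C\bd L$. After passing to a subgroup of finite index we may thus assume that $\bd H$ is Zariski connected and that $\iota(H)\subset\bd H_0$. Let $\bd R$ be the radical of $\bd H$.

We first show that $\Delta:=\iota(H)\cap\bd R$ is Zariski dense in $\bd R$. The image of $\fk h$ in the semisimple Lie algebra of $\bd H/\bd R$ is an ideal. Were it proper, the discrete group $H/H_0$ would have Zariski dense image in a simple group. By the Tits alternative \cite{T} it would then contain a non-abelian free group. This is impossible, since $H$ is closed in $G$ and therefore amenable.

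Consequently a Levi subgroup $S_H$ of $H_0$ satisfies $\bd H_0=\iota(S_H)\bd R_0$, and so $\iota(H)=\iota(S_H)\Delta$. The group $\iota(S_H)$ is compact, hence algebraic, and its dimension is $\dim\bd H-\dim\bd R$. It follows that the Zariski closure of $\Delta$ has the dimension of $\bd R$, as claimed.

Write $\bd R=\bd U_H\bd T$ with $\bd T=\bd R\cap\bd L$, and let $\bd N\subset\bd U_H$ be the derived group of $\bd R$. The closure of a Zariski dense subgroup of a real unipotent group is cocompact \cite[Thm.~2.1]{R}. We apply this to $[\Delta,\Delta]\subset\bd N$ and to the image of $\Delta$ in the vector group $\bd R/\bd N\bd T$. We obtain compact sets $C_1,C_2\subset\bd R$ with $\bd N\subset\Delta C_1$ and
$$\bd R=\Delta C_2\bd N\bd T=\Delta\bd NC_2\bd T=\Delta C_1C_2\bd T .$$
This proves (\ref{synd}).
\end{proof}

\section{Volume growth for amenable groups}

The group $G$ is still simply connected and amenable.

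\subsection{Groups of type R}
The growth estimate below rests on the work of Guivarc'h \cite{G1}; compare also \cite{GS,HS}.

\begin{prop}\label{typeR}
If $G$ is of type {\rm R}, then $V_Z(n)\asymp n^d$ for an integer $d\ge0$. If $d\ge3$, then $Z$ is dispersive.
\end{prop}

\begin{proof}
Take a hull with $\bd G/\bd U$ compact. Then all reductive algebraic subgroups of $\bd G$ are compact, and $\bd U_H\subset\bd U$. The map $\iota$ is proper by Lemma~\ref{proper}, and its image is cocompact by (\ref{synd}) for the subgroup $G$. Hence $\iota$ and the inclusion $\bd U\subset\bd G$ are quasi-isometries for left invariant word metrics. By (\ref{synd}) the sets $\iota(H)$ and $\bd U_H$ have finite Hausdorff distance.

Let $\fk u=\fk u^1\supset\fk u^2\supset\cdots$ be the lower central series, and choose complements $\fk u^j=\fk u_j\oplus\fk u^{j+1}$ such that $\fk u_H=\bigoplus_j(\fk u_H\cap\fk u_j)$. According to \cite{G1} the ball of large radius $n$ in $\bd U$ lies between the sets
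$$\exp\Big\{\sum_jX_j\ \Big|\ X_j\in\fk u_j,\ \|X_j\|\le r^j\Big\}$$
for $r=n/c$ and $r=cn$. Its intersection with $\bd U_H$ thus has Haar measure $\asymp n^{d(H)}$, where $d(H)=\sum_jj\dim(\fk u_H\cap\fk u_j)$.

For a closed subgroup, the Haar measure of such an intersection is comparable with the number of balls of a fixed radius needed to cover it, up to a bounded change of $n$. This passes through quasi-isometries, and we obtain
$$\vol_H(H\cap B^n)\asymp n^{d(H)},\qquad\vol_G(B^n)\asymp n^{d(G)}.$$
Integration along the fibers of $G\to Z$ gives
\begin{align*}
\vol_G(B^n)&\le V_Z(n)\vol_H(H\cap B^{2n}),\\
\vol_G(B^{2n})&\ge V_Z(n)\vol_H(H\cap B^{n})
\end{align*}
(for the second inequality compare \cite[Lemma 4.4]{KKSS}). Hence $V_Z(n)\asymp n^d$ with $d=d(G)-d(H)$.

Now let $\sigma_n$ be the normalized Haar measure on $B^{kn}$. Let $z\in Z$ be such that $A=\{g\in B^{kn}\mid g^{-1}z\in Z_n\}$ is not empty. Then $z\in Z_{2kn}$, so each $y\in Z_{kn}$ has the form $y=xz$ with $x\in B^{3kn}$, and
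$$xA\subset\{g\in B^{4kn}\mid g^{-1}y\in Z_n\}.$$
We take Haar measures and integrate over $y\in Z_{kn}$. This gives
$$\vol_G(A)\,V_Z(kn)\le\vol_G(B^{4kn})\,V_Z(n).$$
Therefore $\sigma_n(A)\le ck^{-d}$, with $c$ independent of $k$, $n$ and $z$. If $d\ge3$ and $k$ is large, this bound is less than $(k+2)^{-2}$.
\end{proof}

\subsection{The exponential radical}
Call $X\in\fk g$ \emph{contracted} if $\Ad(g)^iX\to0$ as $i\to\infty$ for some $g\in G$. The convergence is then exponentially fast. The identity $\exp(tX)=g^{-i}\exp(t\Ad(g)^iX)g^i$ shows that $\exp(tX)$ has word length $O(\log(2+|t|))$.

The contracted elements span an $\Ad(G)$-invariant subspace $\fk e$. It lies in $\fk d$, since $\Ad(G)$ is bounded on $\fk g/\fk d$. The corresponding connected subgroup $E\subset D$ is closed and normal, and $G/E$ is simply connected of type R. This is the exponential radical of \cite{G3,O}.

\begin{prop}\label{exp}
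Let $J$ be as in Proposition~\ref{cocompact}. If $E\not\subset J$, then $Z'=G/J$ is dispersive and has exponential growth.
\end{prop}

\begin{proof}
Let $E^j$ be the last term of the lower central series of $E$ which acts non-trivially on $Z'$. The vector group $W=E^j/E^{j+1}$ acts on $Z'$, and $G$ acts linearly on $W$ by conjugation. Let $W_T$ be the ball of radius $T\ge2$ for a norm on $W$.

The space $W$ has a basis of iterated brackets $[X_1,[X_2,\dots,X_j]]$ of contracted elements. The $t$-fold multiple of such a bracket is represented by the iterated commutator of $\exp(tX_1),\exp X_2,\dots,\exp X_j$. Hence there is a continuous section $W\to E^j$ which maps $W_T$ to elements of word length at most $c\log T$ in $G$.

Next we construct a wandering open set. By Chevalley's theorem $\bd H$ is the stabilizer of a line $\R v$ in an algebraic representation $F$ of $\bd G$. We may assume that $Gv$ spans $F$. The map $gJ\mapsto[gv]$ from $Z'$ to $\Pb(F)$ is injective, so some $X$ in the Lie algebra of $E^j$ is non-zero on $F$. It acts nilpotently, since $\iota(D)\subset\bd U$. Let $a\ge1$ be maximal with $X^a\ne0$ on $F$, and choose $v_1\in Gv$ with $X^av_1\neq0$. Uniformly for $v'$ near $v_1$ we have
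$$[\exp(tX)v']\longrightarrow[X^av']\in\Pb(\ker X)\qquad(|t|\to\infty),$$
whereas $[v_1]\notin\Pb(\ker X)$. Thus there are a non-empty open set $\Omega\subset Z'$ and $w_0\in W$ such that the translates of $\Omega$ by the integral multiples of $w_0$ are pairwise disjoint.

Choose finite sets $\Sigma_0,\Sigma_1\subset G$ with $Z'_1\subset\Sigma_0\Omega$ and $B^2\subset\Sigma_1B$. Then $Z'_n$ is covered by the sets $g\Omega$ with $g\in\Sigma_1^{n-1}\Sigma_0$. For some $q\ge2$ there are at most $q^n$ such elements $g$, and $w_g:=gw_0g^{-1}$ has norm at most $q^n$ for each of them.

Fix $z\in Z'$ and let $A_g=\{w\in W_T\mid(-w)z\in g\Omega\}$. The sets $A_g+iw_g$ with $0\le i\le T/\|w_g\|$ are pairwise disjoint and lie in $W_{2T}$. Hence $A_g$ fills at most the fraction $2^{\dim W}q^n/T$ of $W_T$.

Take $T=q^{3n}$, and let $\sigma_n$ be the image in $G$ of the normalized Lebesgue measure on $W_T$. It is carried by $B^{kn}$ for some $k$ independent of $n$, and
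$$\sigma_n\{x\mid x^{-1}z\in Z'_n\}\le2^{\dim W}q^{-n}\qquad(z\in Z').$$
Thus $Z'$ is dispersive. The left side vanishes outside $Z'_{(k+1)n}$ and has integral $V_{Z'}(n)$ over $Z'$. Hence $V_{Z'}((k+1)n)\ge2^{-\dim W}q^nV_{Z'}(n)$, and the growth is exponential.
\end{proof}

\begin{ex}
Let $G=\R\ltimes\R^2$, where $t$ acts with eigenvalues $e^{\pm t}$. Then $E=\R^2$. For $H=\Z^2$ we have $J=E$, and $Z$ has linear growth although $G$ grows exponentially. For $H=\R$ the space $Z$ is the plane with Lebesgue measure, and Proposition~\ref{exp} applies.
\end{ex}

\section{The semisimple part}

Now $G$ is an arbitrary simply connected Lie group. Let $\fk s_{\rm n}$ be the sum of the non-compact simple ideals of a Levi subalgebra, and let $\fk m$ be the span of all $\Ad(G)$-conjugates of $\fk s_{\rm n}$. This is a perfect ideal. The corresponding connected subgroup $M$ is closed, and $G/M$ is simply connected and amenable.

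Let $\mathcal U(Z)$ be the space of bounded functions on $Z$ on which $G$ acts continuously for the supremum norm. The space $Z$ is called \emph{amenable} if $\mathcal U(Z)$ has a $G$-invariant mean. By Eymard's theorem \cite{Ey} this holds if and only if $L^2(Z)$ has almost invariant vectors. The following lemma is essentially known, see \cite{G2}.

\begin{lemma}\label{nonamen}
If $Z$ is not amenable, then it has exponential growth and every adapted measure is transient on it.
\end{lemma}

\begin{proof}
There are $r$ and $\epsilon>0$ such that every $f\in L^2(Z)$ satisfies $\|\pi(g)f-f\|\ge\epsilon\|f\|$ for some $g\in B^r$. For $f=1_{Z_n}$ this gives $V_Z(n+r)\ge(1+\epsilon^2/2)V_Z(n)$.

Suppose that an adapted $\mu$ is recurrent. Then (\ref{hardy}) fails, so there are unit vectors $f_k$ with $\En_\mu(f_k)\to0$. Along a subsequence, $\|\pi(g)f_k-f_k\|\to0$ for $\mu$-almost all $g$. Take a weak-$*$ cluster point of the corresponding means $\varphi\mapsto\langle\varphi f_k,f_k\rangle$ on $\mathcal U(Z)$. Its stabilizer is a closed subgroup of full $\mu$-measure, hence equal to $G$. This is a contradiction.
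\end{proof}

We also need a version of Furstenberg's argument for the Borel density theorem.

\begin{lemma}\label{density}
If $Z$ is amenable, then every $H$-stable subspace of a finite dimensional real representation of $G$ is $M$-stable.
\end{lemma}

\begin{proof}
By passing to an exterior power it suffices to show that an $H$-stable line $\ell\subset F$ lies in $F^M$. As $M$ is perfect, $F'=F/F^M$ has no non-zero $M$-fixed vector. If $\ell\not\subset F^M$, we obtain an equivariant map $Z\to\Pb(F')$, and the mean yields a $G$-invariant probability measure on $\Pb(F')$.

If $X\in\fk g$ is nilpotent on $F'$, then each orbit of $\exp(tX)$ converges to a point of $\Pb(\ker X)$. By Poincar\'e recurrence the measure is supported there. But $\fk m$ is generated by such elements, namely by root vectors in the conjugates of $\fk s_{\rm n}$. Hence the support is empty, which is absurd.
\end{proof}

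\begin{prop}\label{reduce}
Let $Z$ be amenable, and assume one of the following:
\begin{enumerate}
\item[(A)] $\fk g$ has no quotient $\fk{so}(m,1)$ or $\fk{su}(m,1)$ with $m\ge2$;
\item[(B)] $H/H_0$ has no non-abelian free subgroup.
\end{enumerate}
Then $Z\to G/\overline{MH}$ has finite volume.
\end{prop}

\begin{proof}
Assume (A). The connected subgroup $S_{\rm n}$ with Lie algebra $\fk s_{\rm n}$ has property (T), see \cite[Thm.~3.5.4]{BHV}. It therefore fixes a non-zero $f\in L^2(Z)$.

Let $\fk a$ be a maximal split abelian subalgebra of $\fk s_{\rm n}$. The weight spaces of $\fk a$ in $\fk g$ with non-zero weight generate a subalgebra which is normalized by the zero weight space. It is thus an ideal. It contains $\fk s_{\rm n}$, and hence $\fk m$. By Mautner's lemma $f$ is fixed by $M$.

The space $L^2(Z)^M$ is $G$-stable. After a convolution we may therefore assume that $f$ is continuous. Since $M$ is normal, $f$ is right invariant under $M$ and $H$ as a function on $G$, and so it descends to $G/\overline{MH}$. For small $\epsilon>0$ the set $\{|f|>\epsilon\}$ is open and non-empty there, and its preimage in $Z$ has finite measure.

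Assume (B). We show that $M\subset H$. Let $p:G\to S$ be a surjection onto a non-compact simple adjoint group. By Chevalley's theorem and Lemma~\ref{density}, $p(H)$ is Zariski dense in $S$. Hence $dp(\fk h)$ is an ideal of $\fk s$. It is non-zero by (B) and the Tits alternative, so $dp(\fk h)=\fk s$.

By Lemma~\ref{density}, $\fk m$ normalizes $\fk h$. Thus $\fk h\cap\fk m$ is an ideal of $\fk m$ which contains $[\fk h,\fk m]$, and it maps onto $\fk s$ for every $p$ as above. Now $\fk s_{\rm n}$ is a Levi subalgebra of $\fk m$, and an ideal is the sum of its intersections with a Levi subalgebra and with the radical. It follows that $\fk s_{\rm n}\subset\fk h$. The same holds for all conjugates of $\fk s_{\rm n}$, and so $\fk m\subset\fk h$.
\end{proof}

\section{Cyclic coverings in rank one}

In this section $S$ is the adjoint group of $\fk{so}(m,1)$ or $\fk{su}(m,1)$, where $m\ge2$.

\subsection{A character which is non-trivial on a cusp}

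\begin{lemma}\label{theta}
There exist a torsion-free non-uniform lattice $\Lambda\subset S$, a surjective homomorphism $\alpha:\Lambda\to\Z$ and a unipotent element $u\in\Lambda$ with $\alpha(u)\ne0$.
\end{lemma}

The construction of characters from the oscillator representation is due to Kazhdan \cite{K}, see also \cite[Ch.~VIII]{BW}. For results on their behavior at cusps see \cite{Eys,LP}. We make no claim of novelty for the lemma, but include a proof which covers both families.

\begin{proof}
Let $e_1,\dots,e_{m+1}$ be the standard basis of $\C^{m,1}$, with $e_{m+1}$ negative. The imaginary part of the Hermitian form is a symplectic form defined over $\mathbb Q$. The metaplectic covering splits over $\SU(m,1)$, so this group acts by the oscillator representation $\omega$ on a Schwartz space $\Sc$. We use the Fock and Schr\"odinger models of $\omega$ and the theta transformation law, for which we refer to \cite{BW,LV}.

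Let $\fk{su}(m,1)=\fk k\oplus\fk p$ be the standard Cartan decomposition. In the Fock model $\C[\zeta_1,\dots,\zeta_m,\eta]\subset\Sc$ the space $\fk p_\C$ acts by the span of the operators $\zeta_i\eta$ and $\partial_{\zeta_i}\partial_\eta$. The algebra $\fk k_\C$ acts by the span of their commutators
$$\zeta_j\partial_{\zeta_i}+\delta_{ij}(\eta\partial_\eta+1).$$
These operators also act on $\C[\zeta,\eta,\eta^{-1}]$. The formulas show that $\beta(X):=X\cdot\eta^{-1}$ is a polynomial for every $X$, and that $\beta$ vanishes on $\fk k$. Thus $\beta$ is a relative Lie algebra cocycle with values in $\Sc$. It defines a closed equivariant $1$-form on the symmetric space. Integration gives a cocycle $b:\SU(m,1)\to\Sc$ with
\begin{equation}\label{cocycle}
b(\exp TX)=\int_0^T\omega(\exp tX)\beta(X)\,dt .
\end{equation}

Put $e=e_m+e_{m+1}$, and define a rational nilpotent element $X\in\fk{so}(m,1)$ by $Xv=\langle v,e\rangle e_1-\langle v,e_1\rangle e$. Its component in $\fk p$ involves only $e_1$ and $e_{m+1}$, so $\beta(X)$ is a non-zero multiple of $\zeta_1$. Let $u_t=\exp tX$.

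We pass to the Schr\"odinger model $\Sc=\Sc(\C\times\R^{m-1})$ attached to the splitting $\C^{m,1}=\C^{1,1}\oplus\C^{m-1}$ and the rational Lagrangian $\C e\oplus\R^{m-1}$. There $\beta(X)=\phi_1\otimes\phi_0$, with $\phi_1$ a Gaussian on $\C$ and $\phi_0\ne0$. The elements $u_t$ lie in the unipotent radical of the symplectic stabilizer of $\C e$. Hence they act by
$$(\omega(u_t)\phi)(s,\cdot)=\tau_{s,t}\,\phi(s,\cdot)\qquad(s\in\C),$$
where $\tau_{s,t}$ is an operator of the Heisenberg group on $\Sc(\R^{m-1})$, and $\tau_{0,t}=1$.

Let $\Theta_0$ be summation over a rational translate of a rational lattice in $\R^{m-1}$, chosen so that $\Theta_0(\phi_0)\neq0$. The numbers $\Theta_0(\tau_{s,t}\phi_0)$ are bounded, since $\tau_{s,t}$ is a translation followed by multiplication with a function of modulus one. For a positive integer $N$ put
$$\Theta(\phi)=\sum_{s\in N\Z[i]}\Theta_0(\phi(s,\cdot)).$$
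As $N\to\infty$ we have, uniformly in $t$,
$$\Theta(\omega(u_t)\beta(X))\longrightarrow\phi_1(0)\,\Theta_0(\phi_0)\ne0 .$$
Fix a large $N$. Then (\ref{cocycle}) gives $\Theta(b(u_T))\ne0$ for all $T>0$.

By the theta transformation law, $\Theta$ is fixed by a torsion-free subgroup $\Lambda'$ of finite index in $\SU(m,1;\Z[i])$. Therefore $\Theta\circ b:\Lambda'\to\C$ is a homomorphism. Let $\Lambda$ be $\Lambda'$ or $\Lambda'\cap\SO_0(m,1)$, according to the case. It embeds as a lattice in $S$ and contains $u=u_T$ for some $T>0$. In particular it is non-uniform. Since $\Lambda$ is finitely generated, $\Theta(b(\Lambda))$ is free abelian. We obtain $\alpha$ by mapping this group onto $\Z$ in such a way that $\Theta(b(u))$ survives.
\end{proof}

\subsection{Recurrence of the covering}

\begin{prop}\label{counter}
Let $\Gamma=\ker\alpha$. Then $Z=S/\Gamma$ has exponential growth, and every compactly supported symmetric measure on $S$ is recurrent on $Z$.
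\end{prop}

\begin{proof}
The projection $Z\to S/\Lambda$ is a covering with group $\Z$. The points $u^iz_0$ are distinct and lie in one fiber, so their orbits under a small neighborhood of the identity are disjoint and have equal volume. As $u^i$ has word length $O(\log(2+|i|))$ in $S$, the growth is exponential.

Let $Y$ be the symmetric space of $S$, with base point $o$ and maximal sectional curvature $-1$. Put $\kappa=1$ in the real case and $\kappa=2$ in the complex case. Choose a $\Lambda$-invariant family of disjoint horoballs at the cusps, and let $t(y)$ be the distance from $y$ to the complement of their union. The part of $\Lambda\backslash Y$ where $t>t_0$ has volume $O(e^{-(m-1)t_0})$ in the real case and $O(e^{-2mt_0})$ in the complex case. Hence $\ell=e^{\kappa t}$ satisfies
\begin{equation}\label{tail}
\vol_{\Lambda\backslash Y}\{\ell>s\}\le c/s\qquad(s>0).
\end{equation}

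Take a Borel fundamental domain $\mathcal F\subset Y$ which consists of a bounded set and finitely many cusp regions. Each cusp region is a union of geodesic rays running to the cusp from a bounded subset of the horosphere. Define $h:Y\to\Z$ by $h=\alpha(\lambda)$ on $\lambda\mathcal F$. With $r=\max_{g\in B}d(o,go)$ we claim that
\begin{equation}\label{jump}
|h(y)-h(y')|\le c\,\ell(y)\qquad\text{if }d(y,y')\le r .
\end{equation}

We may assume $y\in\mathcal F$ and $y'\in\lambda\mathcal F$. If $t(y)\le r$, only finitely many $\lambda$ occur. Otherwise the segment from $y$ to $y'$ lies in one horoball, and $\lambda$ belongs to its stabilizer $\Pi$. The projection of the segment to the bounding horosphere has length at most $re^{\kappa(t(y)+r)}$. Since $\Pi$ acts properly and cocompactly on the horosphere, $\lambda$ has word length at most $c\,\ell(y)$ in $\Pi$. This proves (\ref{jump}).

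We regard $h$ and $\ell$ as functions on $Z$ by means of $g\Gamma\mapsto\Gamma g^{-1}o$, and put $f_k=\max(1-|h|/k,0)$. On each fiber of $Z\to S/\Lambda$ the function $h$ takes every integer value once. Hence $f_k\in L^2(Z)$. For $g\in B$ the function $\pi(g)f_k-f_k$ is non-zero at no more than $4k$ points of a fiber, and by (\ref{jump}) it is bounded there by $c\min(\ell,k)/k$. With (\ref{tail}) we obtain
$$\|\pi(g)f_k-f_k\|^2\le\frac ck\int_{\Lambda\backslash Y}\min(\ell,k)^2=\frac ck\int_0^k2s\,\vol_{\Lambda\backslash Y}\{\ell>s\}\,ds\le c .$$
Now Corollary~\ref{cutoff} applies.
\end{proof}

\section{Main theorem on recurrence}

We return to an arbitrary connected Lie group $G$.

\begin{theorem}\label{final}
Let $Z=G/H$ be unimodular, and assume {\rm (A)} or {\rm (B)} of Proposition~\ref{reduce}. Then exactly one of the following holds.
\begin{enumerate}
\item The growth of $Z$ is exponential, and every adapted measure is transient on $Z$.
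\item There is a closed subgroup $J\supset H$ such that $Z\to G/J$ has finite volume and $G$ acts on $G/J$ through a group of type {\rm R}. Moreover, $V_Z(n)\asymp n^d$ for an integer $d\ge0$. If $d\ge3$, every adapted measure is transient on $Z$. If $d\le2$, every compactly supported symmetric measure is recurrent on $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $G$ is simply connected. This changes $H/H_0$ by an extension with abelian kernel, so (B) is preserved.

If $Z$ is not amenable, then (1) holds by Lemma~\ref{nonamen}. Otherwise Proposition~\ref{reduce} and Lemma~\ref{fibre} allow us to replace $H$ by $\overline{MH}$, and then $G$ by the amenable group $G/M$.

Let $J$ be as in Proposition~\ref{cocompact}. Then $Z\to G/J$ has finite volume. If $E\not\subset J$, we obtain (1) from Propositions~\ref{exp} and \ref{criterion} and Lemma~\ref{fibre}. If $E\subset J$, then $G/J$ is a homogeneous space of $G/E$. Propositions~\ref{typeR} and \ref{criterion} and Lemma~\ref{fibre} give the assertions in (2) on growth and transience. The assertion on recurrence is Corollary~\ref{cutoff}, applied to the original space $Z$.
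\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There are compactly supported symmetric measures on $G$ which have a density. Hence Theorem~\ref{final} gives (QG) under either (A) or (B), both for adapted and for spread out measures.

If (A) fails, then $G$ maps onto one of the groups $S$ of the previous section. The space $S/\Gamma$ of Proposition~\ref{counter} is then a unimodular homogeneous space of $G$ with exponential growth, on which all these measures are recurrent. Thus (QG) fails for it.
\end{proof}

\begin{thebibliography}{KKSS}

\bibitem[Ba]{Ba} P. Baldi, \emph{Caract\'erisation des groupes de Lie connexes r\'ecurrents}, Ann. Inst. H. Poincar\'e Sect. B \textbf{17} (1981), 281--308.

\bibitem[BLP]{BLP} P. Baldi, N. Lohou\'e and J. Peyri\`ere, \emph{Sur la classification des groupes r\'ecurrents}, C. R. Acad. Sci. Paris S\'er. A \textbf{285} (1977), 1103--1104.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

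\bibitem[Be]{Be} T. B\'enard, \emph{Some asymptotic properties of random walks on homogeneous spaces}, arXiv:2104.13181.

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Ey]{Ey} P. Eymard, \emph{Moyennes invariantes et repr\'esentations unitaires}, Lecture Notes in Math. \textbf{300}, Springer, 1972.

\bibitem[Eys]{Eys} P. Eyssidieux, \emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, arXiv:1805.00767.

\bibitem[GS]{GS} L. Gallardo and R. Schott, \emph{Marches al\'eatoires sur les espaces homog\`enes de certains groupes de Lie de type rigide}, Ast\'erisque \textbf{74} (1980), 149--170.

\bibitem[G1]{G1} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France \textbf{101} (1973), 333--379.

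\bibitem[G2]{G2} Y. Guivarc'h, \emph{Quelques propri\'et\'es asymptotiques des produits de matrices al\'eatoires}, Lecture Notes in Math. \textbf{774}, Springer, 1980, 177--250.

\bibitem[G3]{G3} Y. Guivarc'h, \emph{Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire}, Ast\'erisque \textbf{74} (1980), 47--98.

\bibitem[GR]{GR} Y. Guivarc'h and C. R. E. Raja, \emph{Recurrence and ergodicity of random walks on linear groups and on homogeneous spaces}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 1313--1349.

\bibitem[HS]{HS} W. Hebisch and L. Saloff-Coste, \emph{Gaussian estimates for Markov chains and random walks on groups}, Ann. Probab. \textbf{21} (1993), 673--709.

\bibitem[HR]{HR} H. Hennion and B. Roynette, \emph{Un th\'eor\`eme de dichotomie pour une marche al\'eatoire sur un espace homog\`ene}, Ast\'erisque \textbf{74} (1980), 99--122.

\bibitem[K]{K} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

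\bibitem[KKSS]{KKSS} F. Knop, B. Kr\"otz, E. Sayag and H. Schlichtkrull, \emph{Volume growth, temperedness and integrability of matrix coefficients on a real spherical space}, J. Funct. Anal. \textbf{271} (2016), 12--36.

\bibitem[LV]{LV} G. Lion and M. Vergne, \emph{The Weil representation, Maslov index and theta series}, Birkh\"auser, 1980.

\bibitem[LP]{LP} C. Llosa Isenrich and P. Py, \emph{Groups with exotic finiteness properties and complex Morse theory}, preprint, 2023.

\bibitem[LM]{LM} T. J. Lyons and H. P. McKean, \emph{Winding of the plane Brownian motion}, Adv. Math. \textbf{51} (1984), 212--225.

\bibitem[O]{O} D. V. Osin, \emph{Exponential radicals of solvable Lie groups}, J. Algebra \textbf{248} (2002), 790--805.

\bibitem[P]{P} R. Prohaska, \emph{Spread out random walks on homogeneous spaces}, Ergodic Theory Dynam. Systems \textbf{41} (2021); arXiv:1910.00467.

\bibitem[R]{R} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

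\bibitem[RS]{RS} C. R. E. Raja and R. Schott, \emph{Recurrent random walks on homogeneous spaces of $p$-adic algebraic groups of polynomial growth}, Arch. Math. \textbf{91} (2008), 379--384.

\bibitem[S]{S} R. Schott, \emph{Marches al\'eatoires sur les espaces homog\`enes des groupes nilpotents connexes \`a g\'en\'eration compacte}, Ann. Sci. Univ. Clermont-Ferrand II Math. \textbf{19} (1981), 237--242.

\bibitem[T]{T} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem[VSC]{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge Univ. Press, 1992.

\end{thebibliography}

\end{document}
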